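\documentclass{amsart}
\usepackage{amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\eps{\varepsilon}
\newcommand\te{\tilde{\varepsilon}}
\newcommand\ee{\mathbf{e}}
\newcommand\Y{\mathcal{Y}}
\newcommand\K{\mathcal{K}}
\newcommand\mm{\mathfrak{m}}
\newcommand\spn{\operatorname{span}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}{Definition}
\numberwithin{equation}{section} \numberwithin{thm}{section}

\begin{document}

\title[A Counterexample To Soliton Resolution]{A Counterexample To The Soliton Resolution Conjecture For Fourth-Order Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the soliton resolution conjecture, in its usual form with fixed velocities, for the focusing fourth-order Schr\"odinger equation with a pure power nonlinearity. The result holds in dimensions $5$, $6$ and $7$, for an open interval of mass-supercritical and energy-subcritical exponents. We construct a global solution, bounded in $H^2$, whose nonradiative part is a single soliton that escapes along a spiral. Its speed has a positive limit but its direction turns forever, so that no finite union of thin spacetime cones contains it. There are two main steps. First we show that the equation has a soliton with nonzero velocity and zero momentum. Then we steer this soliton with a sequence of wave packets of arbitrarily small total mass and energy.
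\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the long-time behavior of the focusing fourth-order Schr\"odinger equation on $\R^n$, $n\geq5$,
\begin{equation}\label{eq}
i\partial_tu+\Delta^2u=F(u),\qquad F(u):=|u|^{p-1}u,
\end{equation}
with $1+\frac8n<p<p_*:=1+\frac8{n-4}$. The model comes from nonlinear optics \cite{KS}. We refer to \cite{BKS} for its dispersive estimates, to \cite{Guo} for scattering below the ground state, and to \cite{BL} for blow-up. We will use the standard local theory (see \cite{Pau,Roy}):

\begin{thm}\label{thm:local}
Equation (\ref{eq}) is locally well-posed in $H^2$. The time of existence depends only on the norm of the data, and the flow is Lipschitz on bounded sets. Solutions are unique in $L^\infty_tH^2$, and they conserve mass, energy and momentum.
\end{thm}

A \emph{soliton} is a solution $e^{-i\omega t}\Phi(x-vt)$ with $0\neq\Phi\in H^2$. The \emph{soliton resolution conjecture} predicts that a solution which is bounded in $H^2$ satisfies, as $t\to\infty$,
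\begin{equation}\label{SR}
u(t)=e^{it\Delta^2}u_++\sum_{j=1}^Je^{i\theta_j(t)}\Phi_j(\cdot-x_j(t))+o_{H^2}(1),\qquad |x_j(t)-x_k(t)|\to\infty\quad(j\ne k),
\end{equation}
where $\Phi_j$ is the profile of a soliton of velocity $v_j$ and $x_j(t)/t\to v_j$.

For the second-order equation in dimensions $n\geq5$, Tao \cite{Tao} proved that the nonradiative part $u(t)-e^{it\Delta}u_+$ approaches the sums of boundedly many translates of a compact set. The counterpart for (\ref{eq}) is the subject of Roy's paper \cite{Roy}, which leaves open whether the nonradiative part is a finite sum of stationary or travelling solitons. More recently Jia \cite{Jia} obtained the velocities for the $\dot H^{1/2}$-critical second-order equation in dimensions $n\geq5$: a bounded solution scatters outside finitely many arbitrarily thin cones $|x/t-v_j|\leq\delta$. Hassell, Jia and Wu \cite{HJW} propose this property as a weak form of the conjecture for second-order equations. In the other direction, Chen, Holmer and Shen \cite{CHS} showed for the energy-critical wave equation that a profile may drift within its conformal class. They propose a reformulation in which the profiles may vary but the velocities are fixed.

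We show that for (\ref{eq}) even the velocities may fail to exist.

\begin{thm}{\textbf{``Failure of soliton resolution''}}\label{thm:main}
Let $n\in\{5,6,7\}$. There is $p_n<p_*$ such that for $p_n<p<p_*$ equation (\ref{eq}) has a solution $u\in C(\R;H^2)$, with $\sup_{t\in\R}\|u(t)\|_{H^2}<\infty$, that has the following two properties.
\begin{itemize}
\item[(a)] For every finite set $\mathcal V\subset\R^n$ there is $\delta>0$ such that, for all $\varphi\in L^2$,
\[
\limsup_{t\to\infty}\int_{\operatorname{dist}(x/t,\mathcal V)>\delta}|u(t)-e^{it\Delta^2}\varphi|^2\,dx>0 .
\]
\item[(b)] There is no decomposition (\ref{SR}), even with arbitrary $\Phi_j\in H^2$ and without any condition on $x_j(t)/t$.
\end{itemize}
\end{thm}

The restriction $p>p_n$ serves only to verify the following property.

\begin{defin}{\textbf{``Nondegenerate ground state''}}
A real radial solution $0\neq Q\in H^2$ of $\Delta^2Q+Q=F(Q)$ is a nondegenerate ground state if the real-linear operator $L_Q:=\Delta^2+1-F'(Q)$ on $H^2(\R^n;\mathbb C)$ has Morse index one and kernel $\spn\{iQ,\partial_1Q,\dots,\partial_nQ\}$.
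\end{defin}

\begin{prop}{\textbf{``Nondegeneracy''}}\label{prop:ND}
If $n\in\{5,6,7\}$ and $p<p_*$ is close enough to $p_*$, then a nondegenerate ground state exists.
\end{prop}

Let $R_\alpha$ be the rotation of angle $\alpha$ in the plane $(x_1,x_2)$.

\begin{thm}{\textbf{``A spiralling soliton''}}\label{thm:spiral}
Let $n\in\{5,6,7\}$ and $3\leq p<p_*$. Assume that a nondegenerate ground state exists. Then (\ref{eq}) has a soliton $e^{-it}\Phi(x-cte_1)$ with $c>0$ and zero momentum. Moreover, for every small $\beta>0$ there are a global solution $u$, bounded in $H^2$ on $\R$, a function $u_+\in H^2$, and $C^1$ functions $\theta,\alpha,y$, with $y(t)$ in the plane $(x_1,x_2)$, such that for large $t$
\begin{gather}
\big\|u(t)-e^{it\Delta^2}u_+-e^{i\theta(t)}\Phi\big(R_{\alpha(t)}^{-1}(\cdot-y(t))\big)\big\|_{H^2}+|\dot y(t)-cR_{\alpha(t)}e_1|\lesssim_\beta t^{-1},\label{conc1}\\
\alpha(t)\approx\beta\log t,\qquad \Big|\frac{y(t)}t-cR_{\alpha(t)}e_1\Big|\lesssim\beta.\label{conc2}
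\end{gather}
\end{thm}

\begin{rem}
We comment on the scope of these results.
\begin{itemize}
\item The obstruction (a) concerns only the position of the mass. It is not removed by letting the profiles in (\ref{SR}) rotate, dilate or change shape.
\item The nonradiative part is precompact modulo translations, and each of its limits is the profile of a soliton. So the example is compatible with \cite{Roy}, and with resolution along sequences of times.
\item The soliton $\Phi$ is unstable, as is expected of all solitons in this range of exponents. We claim nothing about generic data.
\item We do not prove nondegeneracy for $p$ far from $p_*$. The restriction $n\leq7$ comes from the condition $p\geq3$, which makes $F$ of class $C^3$.
\end{itemize}
\end{rem}

\section{Basic estimates}

From now on $n\in\{5,6,7\}$ and $3\leq p<p_*$. Let $\rho(x):=\la x\ra^{-10}$.

\begin{prop}{\textbf{``Fast free waves''}}\label{prop:free}
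Let $c>0$, let $\chi\in C_c^\infty(\{\frac12\leq|\xi|\leq2\})$, and let $K\geq1$ satisfy $K^3\geq100c$. Then, uniformly in $K$,
\begin{equation}\label{locdec}
\big\|\rho(x-cte_1)e^{i(t-s)\Delta^2}\chi(D/K)\rho(x-cse_1)\big\|_{L^2\to L^2}\lesssim\la K^3(t-s)\ra^{-10}.
\end{equation}
If $\varphi$ ranges over a bounded subset of $\mathcal S$ and $\hat\varphi$ is supported in $\{\frac K2\leq|\xi|\leq2K\}$, then for all $j,l$
\begin{equation}\label{disp}
\|\nabla^je^{it\Delta^2}\varphi\|_{L^\infty}\lesssim_{K,j}\la t\ra^{-5/2},\qquad\sup_{|x|\leq3c|t|}|\nabla^je^{it\Delta^2}\varphi|\lesssim_{K,j,l}\la t\ra^{-l}.
\end{equation}
\end{prop}

\begin{proof}
On the annulus the Hessian of $|\xi|^4$ is nondegenerate and $|\nabla|\xi|^4|\geq K^3/2$. So (\ref{disp}) follows from stationary and nonstationary phase. For (\ref{locdec}) assume $R:=K^3|t-s|\geq1$. Up to an error $O(R^{-10})$ we may restrict both weights to balls of radius $R/10$. The kernel is then evaluated at points at distance at most $R/4$, where it is $O_l(K^n(KR)^{-l})$ for all $l$.
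\end{proof}

We also recall a standard elliptic fact.

\begin{prop}{\textbf{``Decay of solitons''}}\label{prop:decay}
Assume that $|\xi|^4+v\xi_1+\omega>0$ on $\R^n$, and that $\Phi\in H^2$ solves $(\Delta^2+\omega-iv\partial_1)\Phi=F(\Phi)$. Then $\Phi$ and its derivatives of order at most six are continuous and decay exponentially. If $Y$ is a generalized eigenfunction of $i(\Delta^2+\omega-iv\partial_1-F'(\Phi))$ for an eigenvalue outside $i\R$, then $\la x\ra Y\in H^4$.
\end{prop}

Indeed, the subcritical bootstrap gives $\Phi\in W^{7,q}$ for $2\leq q<\infty$. The potentials therefore vanish at infinity. They can be absorbed in exponentially weighted norms, because the relevant symbols do not vanish in a complex strip.

\section{Notation}

We regard all function spaces as real, with $\la f,g\ra:=\Re\int f\bar g$, and we complexify them when we speak of spectra. We write $\|\cdot\|$ for the $H^2$ norm and $\|\cdot\|_q$ for the $L^q$ norm. The notation $a-$ stands for any number slightly smaller than $a$. Let
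\[
M(u):=\tfrac12\|u\|_2^2,\qquad E(u):=\tfrac12\|\Delta u\|_2^2-\tfrac1{p+1}\|u\|_{p+1}^{p+1},\qquad P(u):=\tfrac12\la i\nabla u,u\ra .
\]
Then (\ref{eq}) reads $\partial_tu=iE'(u)$, and $e^{-i\omega t}\Phi(x-vt)$ is a solution exactly when $\Phi$ is a critical point of $E+\omega M-v\cdot P$.

Let $X\subset H^2$ consist of the functions that are radial in $(x_3,\dots,x_n)$. It is preserved by the flow, and on $X$ the momentum lies in the plane $(x_1,x_2)$, which we identify with $\R^2$. The subscripts $e$ and $o$ denote the parts of a subspace of $X$ that are even and odd in $x_2$. Let $\ee(\alpha):=R_\alpha e_1$ and $\ee^\perp(\alpha):=R_\alpha e_2$. For $g=(\theta,y,\alpha)\in\R\times\R^2\times\R$ let
\[
\tau_gf:=e^{i\theta}f(R_\alpha^{-1}(\cdot-y)).
\]
The generator of the rotations is $\Omega:=x_2\partial_1-x_1\partial_2$.

We identify a symmetric operator $L$ with the form $\la L\cdot,\cdot\ra$. Its \emph{index} on a subspace is its Morse index there. All our forms are compact perturbations of an inner product of $H^2$.

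\section{Organization of the paper and novelties}

In Section \ref{sec:sol} we construct the soliton $\Phi$, and in Section \ref{sec:lin} we study the linearized flow around it. Section \ref{sec:mod} sets up a boundary value problem on a long time interval and proves a priori estimates for it. In Section \ref{sec:con} we solve this problem and prove Theorems \ref{thm:spiral} and \ref{thm:main}. The construction of the wave packets and the proof of Proposition \ref{prop:ND} are postponed to Sections \ref{sec:pack} and \ref{sec:ND}.

The first novelty is a moving soliton without momentum. For the second-order equation this is excluded by Galilean invariance. The tail of $Q$ oscillates, so two copies of $Q$ with phase difference $\pi/2$ are in equilibrium at certain large distances. The overlap of their tails carries momentum, and a small nonzero velocity cancels it. Bound states due to oscillating tails are familiar in optics \cite{BA}, and so are moving pairs in quadrature for dissipative equations \cite{AAS}. Other travelling waves of fourth-order equations are constructed in \cite{CF}.

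The second novelty is the turning mechanism. Since $P(\Phi)=0$, all rotations of $\Phi$ have the same mass, energy and momentum, although their velocities differ. With a small momentum $P$, the energy contains the term $c\,\ee(\alpha)\cdot P$, so that the axis behaves like a pendulum. We maintain a transverse momentum of size $\beta t^{-2}$ by sending a packet of amplitude about $1/t$ at each dyadic time $t$. This produces an angular velocity of size $\beta/t$, which is not integrable.

The idea of moving a soliton by the quadratic impulses of packets with summable amplitudes appears in the work of Chen, Holmer and Shen \cite{CHS}. Their proof uses decay estimates for the linearized flow. We need none: our packets have high frequency, and what they leave behind is controlled by conservation laws. Constructing solutions backward in time, with a topological argument for the unstable modes, goes back to \cite{Mer,CMM}. The index counting of Section \ref{sec:lin} is in the tradition of \cite{GSS,LZ}.

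\section{A travelling soliton with zero momentum}\label{sec:sol}

Let $Q$ be a nondegenerate ground state.

\begin{prop}{\textbf{``Zero momentum and nonzero velocity''}}\label{prop:sol}
For a sequence $r\to\infty$ there are $\Phi\in X_e$, $\omega\to1$ and $v\to0$ such that
\[
(\Delta^2+\omega-iv\partial_1)\Phi=F(\Phi),\qquad P(\Phi)=0,\qquad v\neq0,
\]
and $\Phi-Q-iQ(\cdot-re_1)\to0$ in $H^2\cap L^\infty$. Let
\begin{gather*}
L:=\Delta^2+\omega-iv\partial_1-F'(\Phi),\qquad\ell(\eps):=\big(\la\eps,\Phi\ra,\la\eps,i\partial_1\Phi\ra,\la\eps,i\partial_2\Phi\ra\big),\\
\Y:=X\cap\ker\ell,\qquad\K:=\spn\{i\Phi,\partial_1\Phi,\partial_2\Phi,\Omega\Phi\}.
\end{gather*}
Then $\K$ is a four-dimensional subspace of $\Y$, and it is the null space of the form $L$ on $\Y$. The index of $L$ is $3$ on $\Y_e$ and $0$ on $\Y_o$.
\end{prop}

We first study the tails. Let $\kappa:=2^{-1/2}$, $\varrho(r):=r^{-\frac{n-1}2}e^{-\kappa r}$, and
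\[
U(r):=\la F(Q),Q(\cdot-re_1)\ra,\qquad I(r):=\la Q,Q(\cdot-re_1)\ra .
\]

\begin{lem}\label{lem:tail}
We have $|\nabla^jQ(x)|\lesssim\varrho(1+|x|)$ for $j\leq4$. There are $a>0$ and $\phi_0\in\R$ such that, as $r\to\infty$,
\[
U=a\varrho\sin(\kappa r+\phi_0)+o(\varrho),\qquad I=O(r\varrho),\qquad I'=\tfrac a4r\varrho\cos(\kappa r+\phi_0)+o(r\varrho).
\]
The expansion of $U$ may be differentiated twice.
\end{lem}

\begin{proof}
Perron's theorem \cite[Chapter X]{Har} states that if $z'=(A+o(1))z$ with $A$ constant and $z\not\equiv0$, then $r^{-1}\log|z(r)|$ tends to the real part of an eigenvalue of $A$. For the radial equation of $Q$ these real parts are $\pm\kappa$. So $Q$ decays at the exponential rate $\kappa$, and at no faster rate. In particular $f:=F(Q)$ and $f*f$ are $O(e^{-2\kappa|x|})$.

Let $\zeta:=e^{i\pi/4}=\kappa(1+i)$. For $k$ near $\zeta$ the kernel of $(-\Delta-k^2)^{-1}$ is
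\[
G_k(r)=c_nk^{\frac{n-3}2}r^{-\frac{n-1}2}e^{ikr}(1+O(r^{-1})),\qquad c_n\neq0 .
\]
The mean of $G_k(|x-x'|)$ over a sphere $|x'|=r'$ is $G_k(\max(r,r'))j_k(\min(r,r'))$, where $r=|x|$ and $j_k$ is the spherical mean of $e^{ikx_1}$. Hence, for radial $\varphi=O(e^{-2\kappa|x|})$ and $\hat\varphi(k):=\int e^{ikx_1}\varphi$,
\[
(-\Delta-k^2)^{-1}\varphi=\hat\varphi(k)G_k(r)+O(e^{-3\kappa r/2}).
\]
This may be differentiated twice in $r$, and in $k$ by analyticity. On real functions
\[
(\Delta^2+\omega)^{-1}=\omega^{-1/2}\Im(-\Delta-k^2)^{-1},\qquad k=\zeta\omega^{1/4}.
\]
Applied to $Q=(\Delta^2+1)^{-1}f$, this gives the bound on $Q$, and interior estimates give the bounds on its derivatives. It also gives $\hat f(\zeta)\neq0$, since otherwise $Q$ would decay too fast.

Let $ae^{i\phi_0}:=c_n\zeta^{\frac{n-3}2}\hat f(\zeta)^2$. The expansion of $U=(\Delta^2+1)^{-1}(f*f)$ follows. Finally $I=-\partial_\omega(\Delta^2+\omega)^{-1}(f*f)$ at $\omega=1$, so for $j=0,1$
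\[
I^{(j)}=-\tfrac{ar}4\,r^{-\frac{n-1}2}\,\Im\big((i\zeta)^{j+1}e^{i\phi_0}e^{i\zeta r}\big)+O(\varrho).
\]
It remains to note that $(i\zeta)^2=-i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sol}]
For $s=(r,\gamma)$ with $r$ large let $Q_1:=Q$, $Q_2:=e^{i\gamma}Q(\cdot-re_1)$ and $Q_s:=Q_1+Q_2$. Let $Z_1,\dots,Z_4$ be $iQ_1,\partial_1Q_1,iQ_2,\partial_1Q_2$, and let $N_s$ be their $L^2$-orthogonal complement in $X_e$. For $z=(\varphi,\omega,v,\nu)\in X_e\times\R^6$ let
\[
\mathcal L(s,z):=E(Q_s+\varphi)+\omega\big(M(Q_s+\varphi)-2M(Q)\big)-vP_1(Q_s+\varphi)+\sum_j\nu_j\la\varphi,Z_j\ra .
\]
This function is $C^4$ near $z_0:=(0,1,0,0)$, with bounds independent of $s$.

\underline{Step 1: the reduction}. Since $\la L_QQ,Q\ra<0$, the form $L_Q$ is nonnegative on imaginary functions and on $X_o$. Hence $d_1:=\la L_Q^{-1}i\partial_1Q,i\partial_1Q\ra>0$. Differentiating the equation of $\omega^{\frac1{p-1}}Q(\omega^{\frac14}x)$ in $\omega$ gives
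\[
d_0:=\la L_Q^{-1}Q,Q\ra=\Big(\frac n8-\frac1{p-1}\Big)\|Q\|_2^2>0 .
\]
The compact operator $(\Delta^2+1)^{-\frac12}F'(Q_s)(\Delta^2+1)^{-\frac12}$ is, up to $o(1)$, the sum of the corresponding operators for $Q_1$ and $Q_2$, and the product of the latter two tends to zero in norm. Therefore $L_s:=\Delta^2+1-F'(Q_s)$ is uniformly nondegenerate on $N_s$, with index $2$. For the same reason the matrix $D$ of $(L_s|_{N_s})^{-1}$ on the pair $(Q_s,i\partial_1Q_s)$ tends to $2\operatorname{diag}(d_0,d_1)$. Since this limit is positive definite, $\partial_z^2\mathcal L(s,z_0)$ is uniformly invertible, and
\begin{equation}\label{fiber}
L_s\text{ is uniformly nondegenerate, with index }2,\text{ on }N_s\cap\{Q_s,i\partial_1Q_s\}^\perp .
\end{equation}

Let $\varrho_1:=\varrho(1+|x|)$, $\varrho_2:=\varrho(1+|x-re_1|)$ and
\[
\mathcal E:=E'(Q_s)+Q_s=F(Q_1)+F(Q_2)-F(Q_s).
\]
Since $F\in C^3$ vanishes to third order at $0$, Taylor's formula gives
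\begin{equation}\label{err}
|\partial_s^j\mathcal E|\lesssim\varrho_1\varrho_2(\varrho_1+\varrho_2)\quad(j\leq2),\qquad|\partial_s^j(\mathcal E+F'(Q_2)Q_1)|\lesssim\varrho_1^2\varrho_2\quad(j\leq1).
\end{equation}
As $\varrho_1\varrho_2\lesssim\varrho(r)$, we get $\|\partial_s^j\mathcal E\|_2\lesssim\varrho$. Moreover
\begin{equation}\label{MP}
M(Q_s)-2M(Q)=I(r)\cos\gamma,\qquad P_1(Q_s)=I'(r)\sin\gamma .
\end{equation}
Thus $\partial_s^j\partial_z\mathcal L(s,z_0)=O(\varrho^{1-})$ for $j\leq2$. The implicit function theorem gives a solution $z(s)$ of $\partial_z\mathcal L=0$ such that $z(s)-z_0$ and $z'(s)$ are $O(\varrho^{1-})$. Let $\mathcal R(s):=\mathcal L(s,z(s))$. With errors measured in $C^1$, and using (\ref{err}) in the last step,
\[
\nabla\mathcal R=(\partial_s\mathcal L)(s,z(s))=\la\mathcal E,\partial_sQ_2\ra+O(\varrho^{2-})=-\nabla\big(U(r)\cos\gamma\big)+O(\varrho^{2-}).
\]

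\underline{Step 2: the critical point}. Let $\kappa r_m+\phi_0=2\pi m$. By Lemma \ref{lem:tail}, as $m\to\infty$,
\[
\varrho(r_m)^{-1}\nabla\mathcal R(r_m+\sigma,\gamma)\to-a\nabla\big(e^{-\kappa\sigma}\sin(\kappa\sigma)\cos\gamma\big)\quad\text{in }C^1_{loc}.
\]
So $\mathcal R$ has a nondegenerate saddle point $s=(r_m+o(1),\frac\pi2+o(1))$. Let $z(s)=(\varphi,\omega,v,\nu)$, $\Phi:=Q_s+\varphi$ and $S:=E+\omega M-vP_1$. Then $P_1(\Phi)=0$, hence $P(\Phi)=0$ by symmetry. Also $S'(\Phi)=-\sum\nu_jZ_j$. By elliptic regularity $\Phi\in H^4$ and $\varphi\to0$ in $L^\infty$. The invariances of $S$ and the equation $\nabla\mathcal R(s)=0$ give
\[
\la S'(\Phi),i\Phi\ra=\la S'(\Phi),\partial_1\Phi\ra=0,\qquad\la S'(\Phi),\partial_sQ_2\ra=o(|\nu|).
\]
Up to $o(1)$ the four test functions are $Z_1+Z_3$, $Z_2+Z_4$, $-Z_4$ and $Z_3$. Hence $\nu=0$ and $S'(\Phi)=0$.

\underline{Step 3: the velocity}. Expanding $\partial_z\mathcal L=0$ at $z_0$ we find
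\begin{gather*}
L_s\varphi=(1-\omega)Q_s+v\,i\partial_1Q_s+O_{H^{-2}}(\varrho),\\
\big(\la\varphi,Q_s\ra,\la\varphi,i\partial_1Q_s\ra\big)=-\big(I\cos\gamma,I'\sin\gamma\big)+O(\varrho),
\end{gather*}
where we used (\ref{MP}). Since $\varphi\in N_s$, the left side of the second line is $D(1-\omega,v)+O(\varrho)$. Lemma \ref{lem:tail} now gives
\[
2d_1v=-\Big(\frac a4+o(1)\Big)r\varrho(r)\neq0 .
\]

\underline{Step 4: the index}. Differentiating the equation of $\tau_g\Phi$ at $g=0$ gives
\begin{equation}\label{kernel}
L(i\Phi)=L\partial_1\Phi=L\partial_2\Phi=0,\qquad L\Omega\Phi=v\,i\partial_2\Phi .
\end{equation}
Because $P(\Phi)=0$, both $M(\tau_g\Phi)$ and $P(\tau_g\Phi)$ are independent of $g$. Hence $\K\subset\Y$, and by (\ref{kernel}) $\K$ lies in the null space of $L$ on $\Y$.

Consider the manifold of functions $Q_{s'}+\varphi'$ near $\Phi$ with $\varphi'\in N_{s'}$, $M=2M(Q)$ and $P_1=0$. By the computation of Step 2, its tangent space at $\Phi$ is a complement of $\K_e=\spn\{i\Phi,\partial_1\Phi\}$ in $\Y_e$. The Hessian of $E$ on this manifold is $L$. On the fiber $s'=s$ it is nondegenerate with index $2$, by (\ref{fiber}). The critical value on the fiber over $s'$ is $\mathcal R(s')$, so the Schur complement is $\mathcal R''(s)$, which is nondegenerate with index $1$. This proves the claims on $\Y_e$.

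As in Step 1, $L$ is positive definite on $N_o:=X_o\cap\{\partial_2Q_1,\partial_2Q_2\}^\perp$. Since $\Omega Q_s=-r\partial_2Q_2$, the pairings of $\partial_2\Phi$ and $-r^{-1}\Omega\Phi$ with $(\partial_2Q_1,\partial_2Q_2)$ tend to $\|\partial_2Q\|_2^2(1,1)$ and $\|\partial_2Q\|_2^2(0,1)$. Thus $X_o=\K_o\oplus N_o$, and so $\Y_o=\K_o\oplus(N_o\cap\Y_o)$. This proves the claims on $\Y_o$.
\end{proof}

\section{The linearized flow}\label{sec:lin}

In this section we show that the three negative directions of $L$ on $\Y$ come from hyperbolic modes.

The operator $iL$ is a relatively compact perturbation of a skew-adjoint operator. So its spectrum outside $i\R$ consists of isolated eigenvalues of finite multiplicity. Let $E^\pm\subset X_e$ be the real sum of the generalized eigenspaces in $X_e$ with $\pm\Re\lambda>0$.

\begin{prop}{\textbf{``Hyperbolic modes''}}\label{prop:hyp}
If $r$ is large, then $E^\pm$ are three-dimensional subspaces of $\Y_e$, and the form $L$ vanishes on each of them. It is positive definite on the $L$-orthogonal complement of $E^+\oplus E^-$ in $\Y/\K$.
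\end{prop}

\begin{proof}
The group $e^{tiL}$ acts on $X$. It preserves the form $L$ and, by (\ref{kernel}), the functional $\ell$. Elements of $E^\pm$ decay as $t\to\mp\infty$. Hence $E^\pm\subset\Y_e$ and $L$ vanishes on $E^\pm$. Since $E^\pm\cap\K_e=0$, this forces $\dim E^\pm\leq3$. We have $(iL)^*=i(-iL)i^{-1}$, so the spectral subspace of $(iL)^*$ that is dual to $E^\pm$ is $iE^\mp=LE^\mp$. Thus $L$ pairs $E^+$ with $E^-$ nondegenerately. Let $\Pi$ be the $L$-orthogonal complement of $E^+\oplus E^-$ in $\Y_e/\K_e$. It is invariant, and $L$ is nondegenerate on it, with index $3-\dim E^+$.

We claim that this index is not $1$. We use the classical argument of Pontryagin and Krein. If the index is $1$, the lines of $\Pi$ on which $L\leq0$ are parametrized by the closed unit ball of a Hilbert space. The group acts on this ball by fractional linear maps, which are weakly continuous. By the Schauder--Tychonoff theorem, the fixed point sets at the times $2^{-k}$ form a decreasing sequence of nonempty weakly compact sets. So there are $Y\in\Y_e\setminus\K_e$, representing an element of $\Pi$, and $\lambda\in\R$ with $iLY-\lambda Y\in\K_e$. If $\lambda\neq0$, then $Y$ lies in $E^+$ or $E^-$ modulo $\K_e$, which is impossible. If $\lambda=0$, then $LY\in\spn\{\Phi,i\partial_1\Phi\}$. So $Y$ is in the null space of $L$ on $\Y_e$, which is again impossible. This proves the claim.

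The same reasoning applies with $Q$ in place of $\Phi$. In that case the form on $\Y_e/\K_e$ is nondegenerate with index $1$, because $d_0,d_1>0$. Hence $iL_Q$ has an eigenvalue $\lambda_0>0$ on $X_e$.

Let $\chi_1+\chi_2=1$ be a partition of unity in the variable $x_1/r$ that separates $0$ from $1$. Let $\tilde\chi_j$ be a similar cutoff that equals $1$ on the support of $\chi_j$ and vanishes near the other center. Uniformly for $\lambda$ on a small circle around $\lambda_0$,
\[
(iL-\lambda)\sum_{j=1}^2\tilde\chi_j(iL_{Q_j}-\lambda)^{-1}\chi_j=1+o(1)\quad\text{in }L^2\to L^2 .
\]
Since $iL-\lambda$ is Fredholm of index zero, its inverse is uniformly bounded on the circle. The eigenfunctions $Y_j$ of $iL_{Q_j}$ are almost orthogonal and satisfy $(iL-\lambda_0)Y_j=o(1)$. So the Riesz projection of $iL$ maps $Y_j$ to $Y_j+o(1)$, and $\dim E^+\geq2$. By the claim, $\dim E^+=3$ and $L$ is positive definite on $\Pi$. The odd part is covered by Proposition \ref{prop:sol}.
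\end{proof}

We now fix $\Phi$. After a rescaling, and a reflection in $x_1$ if necessary, $\omega=1$ and $v=c>0$. Let $\pi^\pm$ be the spectral projections onto $E^\pm$. They are given by pairings with elements of $iE^\mp$, and they vanish on $\K$ and on $X_o$. Fix $\Theta_1,\dots,\Theta_4\in X\cap\mathcal S$ that are orthogonal to $E^-$ and dual to a basis of $\K$. By Proposition \ref{prop:hyp} there are $c_1,C>0$ such that, if $\eps\in X$ is orthogonal to all the $\Theta_j$, then
\begin{equation}\label{coerc}
c_1\|\eps\|^2\leq\la L\eps,\eps\ra+C\big(\|\pi^+\eps\|^2+\|\pi^-\eps\|^2+|\ell(\eps)|^2\big).
\end{equation}

\section{Modulation estimates}\label{sec:mod}

\subsection{The boundary value problem}

Let $\Psi(t):=e^{-it}\Phi(\cdot-cte_1)$ and $V(t):=F'(\Psi(t))$. The next proposition provides an approximate solution of the linearized equation that exchanges one unit of transverse momentum with the soliton. It is proved in Section \ref{sec:pack}.

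\begin{prop}{\textbf{``Wave packet''}}\label{prop:pack}
For every $\eta>0$ there are $w\in C^1(\R;\mathcal S\cap X)$ and $h\in C(\R;\mathcal S\cap X)$ with $\partial_tw=i(\Delta^2w-h)$ and the following properties.
\begin{itemize}
\item[(i)] The family $e^{-it\Delta^2}w(t)$ is bounded in $\mathcal S$, with Fourier supports in a fixed annulus as in Proposition \ref{prop:free}. The function $h(t)$ decays in $\mathcal S$ faster than any power of $|t|$.
\item[(ii)] $\displaystyle\int_\R\Big(\|Vw-h\|+\|h\|_{H^1}+\|\rho(\cdot-cte_1)w\|_{H^1}+\|w\|_{H^1}\|Vw-h\|_2\Big)dt\leq\eta$.
\item[(iii)] $\displaystyle\Big|\lim_{t\to\infty}\big(P(w(t))-P(w(-t))\big)-e_2\Big|\leq\eta$.
\end{itemize}
\end{prop}

Let $\beta$ be small, let $\eta:=\beta^3$, and fix the corresponding $w$ and $h$. Let $T$ be large depending on $\beta$. Given $N\geq2$ let $T_k:=2^kT$ and $T':=T_{N+1}$. For
\[
\mu\in[0,1],\qquad\mathbf g=(g_1,\dots,g_N)\in\R^{4N},\qquad b\in E^-,
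\]
we define
\[
\delta_k:=\frac{\mu\beta^{1/2}}{T_k},\qquad W_k(t):=\delta_k\tau_{g_k}w(t-T_k),\qquad H_k(t):=\delta_k\tau_{g_k}h(t-T_k),
\]
and $W:=\sum_{k=1}^NW_k$, $H:=\sum_{k=1}^NH_k$. Thus $\partial_tW=i(\Delta^2W-H)$. In this section no implicit constant depends on $T$, $N$ or $(\mu,\mathbf g,b)$, and dependence on $\beta$ is indicated.

Let $u$ be the solution of (\ref{eq}) with $u(T')=\Phi+b+W(T')$. Let $\mathcal O$ be the set of $(\mu,\mathbf g,b)$ for which $u$ exists on $[-T',T']$ and can be written as
\[
u=\Phi_t+W+\eps,\qquad\Phi_t:=\tau_{g(t)}\Phi,\qquad\te:=\tau_{g(t)}^{-1}\eps\perp\Theta_1,\dots,\Theta_4,
\]
with $g=(\theta,y,\alpha)$ continuous, $g(T')=0$, and
\[
B:=\sup_{[T,T']}t\|\eps(t)\|<\beta^{1/2},\qquad B_0:=\sup_{[-T',T]}\|\eps(t)\|<T^{-2/3}.
\]
By Theorem \ref{thm:local} and the implicit function theorem, $\mathcal O$ is relatively open, and $g$ is unique, is $C^1$ in $t$, and depends continuously on the parameters. Note that $\te(T')=b$. We want to solve
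\begin{equation}\label{BVP}
g_k=g(T_k)\quad(1\leq k\leq N),\qquad\pi^-\te(-T')=0 .
\end{equation}
The first condition says that each packet is aimed at the soliton.

Define the transverse momentum and its expected value by
\[
P_\perp(t):=\ee^\perp(\alpha(t))\cdot P(\Phi_t+\eps),\qquad q(t):=\sum_{T_k>t}\delta_k^2\lesssim\mu\beta t^{-2}.
\]
Since $P(\Phi)=0$, we have
\begin{equation}\label{Pperp}
P_\perp=\la\te,i\partial_2\Phi\ra+O(\|\eps\|^2).
\end{equation}

\begin{prop}{\textbf{``A priori estimates''}}\label{prop:apriori}
If $(\mu,\mathbf g,b)\in\mathcal O$ satisfies (\ref{BVP}), then $B\lesssim\mu^{1/2}\beta$ and $B_0\lesssim_\beta T^{-1}$. If moreover $\mu=1$, then
\begin{equation}\label{turn}
\int_t^{T'}\dot\alpha\,q\gtrsim\beta^2t^{-2}\qquad\text{for }T\leq t\leq T_{N-1}.
\end{equation}
\end{prop}

The rest of this section is the proof.

\subsection{Differential inequalities}

Let $A:=\Phi_t+W$ and
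\[
f:=F(A)-F(\Phi_t)-H,\qquad\mm:=|\dot\theta+1|+|\dot y-c\,\ee(\alpha)|+|\dot\alpha| .
\]
Let $S_\alpha:=E+M-c\,\ee(\alpha)\cdot P$ and $\mathcal X:=-i-c\,\ee(\alpha)\cdot\nabla$. Then $iE'=iS_\alpha'+\mathcal X$ and $S_{\alpha(t)}'(\Phi_t)=0$. We have $\partial_t\Phi_t=\mathcal X\Phi_t+\tau_gZ$, where $Z(t)\in\K$ has norm comparable to $\mm$, and its component along $\Omega\Phi$ is $\dot\alpha$. Hence
\begin{equation}\label{epseq}
\partial_tA=iE'(A)+\tau_gZ+if,\qquad\partial_t\eps=i\big(\Delta^2\eps-F(A+\eps)+F(A)\big)-\tau_gZ-if .
\end{equation}

Let $\sigma(t):=\sum_{k=1}^NT_k^{-1}\la t-T_k\ra^{-5/2}$. By (i) and (\ref{disp}),
\begin{equation}\label{Wbd}
\|W\|\lesssim_\beta\mu T^{-1},\qquad\|W\|_{W^{4,\infty}}+\|f\|_2\lesssim_\beta\mu\sigma .
\end{equation}
We have $\sigma\lesssim T^{-3}$ for $t\leq T$ and for $t=T'$. For $t\geq T$, separating the terms with $T_k\geq t/2$ from the others gives
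\begin{equation}\label{sigma}
\sigma(t)+\|\sigma\|_{L^1(t,\infty)}+\|\sigma\|_{L^2(t,\infty)}\lesssim t^{-1}.
\end{equation}

\begin{lem}\label{lem:diff}
On $\mathcal O$ we have
\begin{equation}\label{mod}
\mm\lesssim\|\eps\|+\|f\|_2 .
\end{equation}
For each fixed $\varphi\in X$ with $\la x\ra\varphi\in H^2$,
\begin{equation}\label{test}
\frac d{dt}\la\te,\varphi\ra=\la iL\te-Z,\varphi\ra+O(\mathfrak e),\qquad\mathfrak e:=\|f\|_2+\|\eps\|^2+\|W\|_\infty\|\eps\| .
\end{equation}
The functional $\mathcal H:=S_\alpha(u)-S_\alpha(A)-\la S_\alpha'(A),\eps\ra$ satisfies
\begin{gather}
\mathcal H=\tfrac12\la L\te,\te\ra+O\big((\|W\|_\infty+\|\eps\|)\|\eps\|^2\big),\label{H1}\\
|\dot{\mathcal H}+c\,\dot\alpha P_\perp|\lesssim\|f\|\,\|\eps\|+\|W\|_{W^{4,\infty}}\|\eps\|^2.\label{H2}
\end{gather}
\end{lem}

\begin{proof}
We have $\partial_t\tau_g\varphi=\mathcal X\tau_g\varphi+O_{L^2}(\mm)$, the operator $\mathcal X$ is skew, and
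\[
|F(A+\eps)-F(A)-F'(\Phi_t)\eps|\lesssim|W||\eps|+|\eps|^2+|\eps|^p .
\]
So (\ref{epseq}) gives (\ref{test}) with the additional error $O(\mm\|\eps\|)$. Taking $\varphi=\Theta_j$ we get (\ref{mod}), and then (\ref{test}) as stated. Estimate (\ref{H1}) is Taylor's formula.

We turn to (\ref{H2}) and write $S=S_\alpha$. The functional $\mathcal H$ depends explicitly on $\alpha$ only through $-c\,\ee(\alpha)\cdot P(\eps)$. By the conservation laws,
\[
\dot{\mathcal H}+c\,\dot\alpha\,\ee^\perp\cdot P(\eps)=-\la S'(A),\partial_tu\ra-\la\partial_tA,S''(A)\eps\ra .
\]
The pairings make sense since $S'(A)$ and $\partial_tA$ lie in $H^2$. Insert $\partial_tu=iS'(u)+\mathcal Xu$ and (\ref{epseq}). The terms containing $\mathcal X$ cancel, because $\la S'(A),\mathcal XA\ra=0$ and $S''(A)\mathcal XA=\mathcal XS'(A)$. The right side becomes
\[
-\la iS'(A),F(A+\eps)-F(A)-F'(A)\eps\ra-\la if,S''(A)\eps\ra-\la S''(A)\tau_gZ,\eps\ra .
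\]
Since $S'(\Phi_t)=0$ we have $\|S'(A)\|_\infty\lesssim\|W\|_{W^{4,\infty}}$. So the first two terms are bounded by the right side of (\ref{H2}). By (\ref{kernel}), $LZ=c\,\dot\alpha\,i\partial_2\Phi$. So the last term is $-c\,\dot\alpha\la\te,i\partial_2\Phi\ra+O(\|W\|_\infty\mm\|\eps\|)$. We conclude with (\ref{mod}) and the identity $P_\perp=\la\te,i\partial_2\Phi\ra+\ee^\perp\cdot P(\eps)$.
\end{proof}

\subsection{The effect of the packets}

From now on we assume (\ref{BVP}). Let $\rho_t:=\rho(\cdot-y(t))$.

\begin{lem}\label{lem:force}
For $T\leq t\leq T'$,
\begin{gather}
\int_t^{T'}\big(\|f\|+\|H\|_{H^1}+\|\rho_sW\|_{H^1}\big)\,ds\lesssim\mu\eta\,t^{-1},\label{f1}\\
\int_t^{T'}\big(|\la\nabla W,f\ra|+\|\rho_sW\|_{H^1}\|f\|_2\big)\,ds\lesssim\mu\eta\,t^{-2}.\label{f2}
\end{gather}
\end{lem}

\begin{proof}
Let $f_k:=F'(\Phi_t)W_k-H_k$. By (\ref{mod}), (\ref{Wbd}) and (\ref{sigma}),
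\begin{equation}\label{mod2}
\mm\lesssim_\beta t^{-1}\quad\text{on }[T,T'].
\end{equation}
In particular $|y(t)-y(T_k)|\leq2c|t-T_k|$. Since $g_k=g(T_k)$, property (i) and (\ref{disp}) give
\begin{equation}\label{rapid}
\|\rho_tW_k\|_{H^1}+\|f_k\|_{L^1\cap H^2}+\|H_k\|_{L^1\cap H^1}\lesssim_\beta\delta_k\la t-T_k\ra^{-10}.
\end{equation}
By (\ref{mod2}), for bounded $s$ the parameters of $\tau_{g_k}^{-1}\Phi_{T_k+s}$ differ from those of $\Psi(s)$ by $O_{\beta,s}(T^{-1})$. The map $g\mapsto F'(\tau_g\Phi)$ is continuous into $W^{2,\infty}$. We use this for bounded $s$ and (\ref{rapid}) for large $s$. For $T$ large, (ii) then yields
\[
\int_T^{T'}\big(\|f_k\|+\|H_k\|_{H^1}+\|\rho_sW_k\|_{H^1}\big)\,ds\lesssim\eta\delta_k,\qquad\int_T^{T'}\|W_k\|_{H^1}\|f_k\|_2\,ds\lesssim\eta\delta_k^2 .
\]
We sum these bounds over $T_k\geq t/2$, and use (\ref{rapid}) when $T_k<t/2$. This controls the terms of (\ref{f1}) and (\ref{f2}) that involve a single packet.

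For two different packets we have $|T_j-T_k|\geq T_k/2$, and so
\begin{equation}\label{cross}
\sum_{j\neq k}\int_t^{T'}\|W_j\|_{W^{1,\infty}}\,\delta_k\la s-T_k\ra^{-10}ds\lesssim_\beta\mu\sum_kT_k^{-7/2}\int_t^\infty\la s-T_k\ra^{-7}ds\lesssim\mu t^{-3}.
\end{equation}
Together with (\ref{rapid}) this controls the cross terms in (\ref{f2}).

It remains to consider
\[
f^\sharp:=f-\sum_kf_k=\int_0^1\big(F'(\Phi_t+\lambda W)-F'(\Phi_t)\big)W\,d\lambda .
\]
By (\ref{Wbd}) and the continuity of $F'''$, $\|f^\sharp\|=o(1)\mu\sigma$ as $T\to\infty$. Moreover $|f^\sharp-F(W)|\lesssim|\Phi_t||W|^2$ and $\la\nabla W,F(W)\ra=0$, so $|\la\nabla W,f^\sharp\ra|\lesssim_\beta\mu\sigma^3$. We conclude with (\ref{sigma}).
\end{proof}

By (\ref{mod}), (\ref{f1}), (\ref{Wbd}) and (\ref{sigma}) we have, for $T\leq t\leq t'\leq T'$,
\begin{equation}\label{cons}
|\alpha(t')-\alpha(t)|\lesssim(B+\eta)\log(2t'/t),\qquad\int_t^{T'}\mathfrak e\lesssim(B^2+\mu\eta)t^{-1}.
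\end{equation}

\begin{lem}\label{lem:mom}
For $T\leq t\leq T'$,
\[
\int_t^{T'}|P_\perp-q|\lesssim(B^2+\mu\beta B+\mu\eta)\,t^{-1}.
\]
\end{lem}

\begin{proof}
The conserved momentum is
\begin{equation}\label{Psplit}
P(u)=P(\Phi_t+\eps)+P(W)+\la i\nabla W,\Phi_t\ra+\la i\nabla W,\eps\ra .
\end{equation}
We compare the terms at the times $t$ and $T'$. By (\ref{epseq}),
\[
\frac d{dt}\la i\nabla W,\eps\ra=\la\nabla H,\eps\ra-\la\nabla W,F(A+\eps)-F(A)\ra-\la i\nabla W,\tau_gZ\ra-\la\nabla W,f\ra .
\]
We have $|F(A+\eps)-F(A)|\lesssim(|\Phi_t|^2+|W|^2)|\eps|+|\eps|^p$ and $\|\eps\|\leq t^{-1}$. So this derivative is bounded by a constant times
\[
t^{-1}\big(\|H\|_{H^1}+\|\rho_tW\|_{H^1}\big)+\|\rho_tW\|_{H^1}\|f\|_2+|\la\nabla W,f\ra|+C_\beta\mu(\sigma^2t^{-1}+\sigma t^{-3}).
\]
By Lemma \ref{lem:force}, the last term of (\ref{Psplit}) varies by $O(\mu\eta t^{-2})$ between $t$ and $T'$. The third term is $O(\|\rho_tW\|_{H^1})$ at time $t$, and $O_\beta(\mu T'^{-10})$ at time $T'$. At time $T'$ the first term is $P(b)=O(B^2T'^{-2})$, because $b\in\Y$.

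Finally $\frac d{dt}P(W)=-\la\nabla W,H\ra$. We apply (i) and (iii) to the diagonal terms and (\ref{cross}) to the others. This gives
\[
P(W(T'))-P(W(t))=\sum_{T_k>t}\delta_k^2\,\ee^\perp(\alpha(T_k))+O(\mu\eta t^{-2})+O_\beta\Big(\sum_k\delta_k^2\la t-T_k\ra^{-9}\Big).
\]
By (\ref{cons}), the first sum is $q(t)\ee^\perp(\alpha(t))+O(\mu\beta(B+\eta)t^{-2})$. Altogether
\[
|P_\perp-q|\lesssim(B^2+\mu\beta B+\mu\eta)t^{-2}+\|\rho_tW\|_{H^1}+C_\beta\sum_k\delta_k^2\la t-T_k\ra^{-9}.
\]
We integrate and use (\ref{f1}). The last term contributes $O_\beta(\mu t^{-2})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}

Since $\pi^\pm$ and $\ell$ vanish on $\K$, (\ref{test}) and (\ref{kernel}) give
\begin{equation}\label{modes}
\frac d{dt}\pi^\pm\te=iL\pi^\pm\te+O(\mathfrak e),\qquad\frac d{dt}\ell(\te)=O(\mathfrak e).
\end{equation}
The quantities $\pi^+\te$ and $\ell(\te)$ vanish at $T'$, and $\pi^-\te$ vanishes at $-T'$. We always integrate the equation of $\pi^+\te$ backward and that of $\pi^-\te$ forward, so that the propagators decay exponentially.

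\underline{Step 1: the interval $[-T',T]$}. Let $\nu^2:=(\mu+B^2)T^{-2}$. We have $\|b\|+\|W\|\lesssim_\beta\nu$, $\ell(b)=0$ and $|\ell(W(T'))|\lesssim_\beta\nu^2$. Evaluating the conserved quantities at $T'$, we get for every $\alpha$
\[
|M(u)-M(\Phi)|+|P(u)|+|S_\alpha(u)-S_0(\Phi)|\lesssim_\beta\nu^2 .
\]
Expanding them around $\Phi_t$, for $t\leq T$, we find
\[
|\ell(\te)|\lesssim_\beta\nu+B_0^2,\qquad|\la L\te,\te\ra|\lesssim_\beta\nu^2+\nu B_0+B_0^3 .
\]
On this interval $\mathfrak e\lesssim_\beta B_0^2+\nu^2$, and $\|\eps(T)\|\leq\nu$. So (\ref{modes}) gives $\|\pi^+\te\|\lesssim_\beta\nu+B_0^2$ and $\|\pi^-\te\|\lesssim_\beta\nu^2+B_0^2$. Since $B_0<T^{-2/3}$, (\ref{coerc}) yields $B_0\lesssim_\beta\nu\lesssim T^{-1}$. In particular $\|\pi^-\te(T)\|\leq(B^2+\mu\eta)T^{-1}$ for $T$ large.

\underline{Step 2: the interval $[T,T']$}. By Step 1, (\ref{modes}) and (\ref{cons}),
\begin{equation}\label{small}
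\|\pi^+\te\|+\|\pi^-\te\|+|\ell(\te)|\lesssim(B^2+\mu\eta)t^{-1}.
\end{equation}
(For $\pi^-$ we split the Duhamel integral at $\max(T,t/2)$.) We have $\la Lb,b\ra=0$ by Proposition \ref{prop:hyp}. So (\ref{H1}), (\ref{H2}) and (\ref{f1}) give
\[
\tfrac12\la L\te,\te\ra=c\int_t^{T'}\dot\alpha P_\perp+O\big((B^3+\mu\eta)t^{-2}\big).
\]
By (\ref{mod}) and the bound $|P_\perp|+q\lesssim t^{-1}$,
\[
\int_t^{T'}|\dot\alpha||P_\perp-q|\lesssim\frac Bt\int_t^{T'}|P_\perp-q|+\frac1t\int_t^{T'}\|f\|_2 .
\]
We apply Lemma \ref{lem:mom} and (\ref{f1}), and then (\ref{coerc}) and (\ref{small}). This gives
\begin{equation}\label{key}
c_1\|\eps(t)\|^2\leq2c\int_t^{T'}\dot\alpha\,q+C(B^3+\beta B^2+\mu\eta)t^{-2}.
\end{equation}
The integral is $O(\mu\beta(B+\eta)t^{-2})$. Hence $B^2\lesssim\mu\beta B+B^3+\beta B^2+\mu\beta^3$. Since $B<\beta^{1/2}$ is small, $B\lesssim\mu^{1/2}\beta$.

\underline{Step 3: the soliton must turn}. Let $\mu=1$ and take $\varphi=i\Omega\Phi$ in (\ref{test}). This function is orthogonal to $\K$, because $\ell(\Omega\Phi)=0$. It is orthogonal to $b$ by parity. By (\ref{kernel}) and (\ref{Pperp}),
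\[
\frac d{dt}\la\te,i\Omega\Phi\ra=c\la\te,i\partial_2\Phi\ra+O(\mathfrak e)=cP_\perp+O(\mathfrak e).
\]
So Lemma \ref{lem:mom} and (\ref{cons}) give
\[
\la\te(t),i\Omega\Phi\ra=-c\int_t^{T'}q+O(\beta^2t^{-1}).
\]
We have $q(s)\geq\beta/(4s^2)$ for $T\leq s<T_N$. Therefore $\|\eps(t)\|\gtrsim\beta t^{-1}$ for $T\leq t\leq T_{N-1}$. The last term of (\ref{key}) is $O(\beta^3t^{-2})$, and (\ref{turn}) follows. \qed

\section{Construction of the solution}\label{sec:con}

\begin{proof}[Proof of Theorem \ref{thm:spiral}]
\underline{Step 1: solving (\ref{BVP})}. Fix $N$ and consider the continuous map
\[
\mathcal F:\mathcal O\to\R^{4N}\times E^-,\qquad\mathcal F(\mu,\mathbf g,b):=\big((g_k-g(T_k))_{k\leq N},\ \pi^-\te(-T')\big).
\]
Its zero set is bounded. The bounds of Proposition \ref{prop:apriori} are strictly better than those that define $\mathcal O$. So, by Theorem \ref{thm:local}, a limit of zeros belongs to $\mathcal O$. The zero set is thus a compact subset of $\mathcal O$, and the Brouwer degree of $\mathcal F(\mu,\cdot)$ on the slice of $\mathcal O$ does not depend on $\mu$.

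For $\mu=0$ the solution does not depend on $\mathbf g$, and Proposition \ref{prop:apriori} forces $b=0$ at a zero. So there is exactly one zero, namely the one with $u(t)=\Psi(t-T')$. Near it $\|\eps\|=O_{T'}(\|b\|)$, so by (\ref{modes})
\[
\pi^-\te(-T')=e^{-2T'iL}b+O_{T'}(\|b\|^2).
\]
Since $\mathcal F(0,\cdot)$ is triangular, its degree is $\pm1$. Hence (\ref{BVP}) has a solution with $\mu=1$.

\underline{Step 2: the limit $N\to\infty$}. We apply the symmetry $\tau_{g(T)}^{-1}$ to this solution, so that now $g(T)=0$. The paths $g$ are uniformly Lipschitz. The solutions are bounded in $H^2$ and uniformly Lipschitz with values in $H^{-2}$. Along a subsequence, the paths converge locally uniformly, $W(t)$ converges in $H^2$, and $u(t)$ converges weakly in $H^2$, for every $t\in\R$. We keep the same letters for the limits.

By Rellich's theorem $u\in L^\infty(\R;H^2)$ solves (\ref{eq}), and by uniqueness it is a strong solution. The orthogonality conditions pass to the limit, so $g$ is $C^1$. The bound $\|\eps(t)\|\lesssim\beta t^{-1}$, (\ref{mod2}) and the first estimate of (\ref{cons}) pass to the limit as well. Let
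\[
w_+:=\lim_{t\to\infty}e^{-it\Delta^2}w(t),\qquad u_+:=\sum_{k\geq1}\delta_k\tau_{g(T_k)}e^{-iT_k\Delta^2}w_+ .
\]
Then
\[
\|W(t)-e^{it\Delta^2}u_+\|\lesssim\sum_k\delta_k\int_{t-T_k}^\infty\|h(s)\|\,ds\lesssim_\beta t^{-1},
\]
and (\ref{conc1}) follows.

\underline{Step 3: the trajectory}. Let $a_j:=\alpha(T_j)-\alpha(T_{j-1})$, so that $a_j=O(\beta)$. On $[T_{j-1},T_j)$ the function $q$ is constant, and tends to $\frac43\beta T_j^{-2}$ as $N\to\infty$. So (\ref{turn}) with $t=T_k$ gives in the limit
\[
\sum_{j>k}4^{k-j}a_j\gtrsim\beta\qquad(k\geq0).
\]
The sum of the left sides over $0\leq k<m$ is $\frac13\alpha(T_m)+O(\beta)$. Together with (\ref{cons}) this proves $\alpha(t)\approx\beta\log t$ for large $t$. Finally, by (\ref{mod2}) and (\ref{cons}),
\[
y(t)=c\int_T^t\ee(\alpha(s))\,ds+O_\beta(\log t)=c(t-T)\ee(\alpha(t))+O(\beta t)+O_\beta(\log t).
\]
This completes the proof of (\ref{conc2}).
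\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $p_*>3$, Proposition \ref{prop:ND} allows us to apply Theorem \ref{thm:spiral}. By (\ref{disp}) or the dispersive estimate of \cite{BKS}, and by density, any free wave in $L^2$ tends to zero in $L^2$ on balls of fixed radius, uniformly in their centers.

By (\ref{conc2}), the curve $y(t)/t$ stays near the circle of radius $c$ and winds around it infinitely often. It therefore has infinitely many limit points. Choose one outside $\mathcal V$, and let $\delta$ be less than its distance to $\mathcal V$. Along the corresponding times, the integral in (a) has lower limit at least $\|\Phi\|_2^2$.

Now suppose that (\ref{SR}) holds. Given $\alpha_0$, choose $t_k\to\infty$ with $\alpha(t_k)\in\alpha_0+2\pi\mathbb Z$. Taking a weak limit of $u(t_k,\cdot+y(t_k))$, we see that $\Phi(R_{\alpha_0}^{-1}\cdot)$ equals some $\Phi_j$ up to phase and translation. So two different angles modulo $2\pi$ give the same $\Phi_j$. Subtracting the two soliton equations, we find that a directional derivative of $\Phi_j\neq0$ vanishes identically. This is impossible in $H^2$, and (b) follows.
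\end{proof}

\section{Wave packets}\label{sec:pack}

In this section we prove Proposition \ref{prop:pack}. Write $V\varphi=V_1\varphi+V_2\bar\varphi$, where $V_1=\frac{p+1}2|\Psi|^{p-1}$. The coefficients $V_1,V_2$ are $C^2$, and they decay exponentially in $x-cte_1$ together with their derivatives.

Let $x'=(x_2,\dots,x_n)$. The function $\bar V(x'):=\int V_1(0,x)\,dx_1$ is nonnegative, nonzero, and decays at infinity. So $\partial_2\bar V>0$ somewhere. By density we can choose $a\in X$ with $\hat a\in C_c^\infty$ and
\begin{equation}\label{norma}
\frac18\int_{\R^n}\partial_2\bar V(x')|a(x)|^2\,dx=1 .
\end{equation}
Let $\chi$ be radial, as in Proposition \ref{prop:free}, and equal to $1$ near $|\xi|=1$. For large $K$ let
\[
w_0:=K^{3/2}e^{it\Delta^2}(e^{iKx_1}a),\qquad h:=\chi(D/K)Vw_0,\qquad w_1:=i\int_t^\infty e^{i(t-s)\Delta^2}h(s)\,ds,
\]
and $w:=w_0+w_1$. Then $\partial_tw=i(\Delta^2w-h)$. By (\ref{disp}), $Vw_0$ decays rapidly in $(t,x)$. This gives (i).

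In the rest of the section the constants do not depend on $K$, and $\rho$ stands for $\rho(x-cte_1)$. Write $w_0=e^{iKx_1}a_t$. The derivatives of $a_t$ are obtained by replacing $a$ with its derivatives. So (\ref{locdec}) gives
\begin{equation}\label{w0}
\|\rho a_t\|\lesssim K^{3/2}\la K^3t\ra^{-10}.
\end{equation}
Consequently, for $j\leq2$,
\[
\|\rho w_0\|_{L^1_tH^j}+\|h\|_{L^1_tH^j}\lesssim K^{j-\frac32},\qquad\|w_1\|_{L^\infty_tL^2}\lesssim K^{-\frac32},\qquad\|w\|_{L^\infty_tH^1}\lesssim K^{\frac52}.
\]
A second application of (\ref{locdec}) gives
\[
\|\rho w_1\|_{L^1_tH^j}\lesssim K^{j-3}\|\rho^{-1}Vw_0\|_{L^1_tL^2}\lesssim K^{j-\frac92}.
\]
Next,
\[
Vw-h=Vw_1+(1-\chi(D/K))\big(e^{iKx_1}V_1a_t+e^{-iKx_1}V_2\bar a_t\big).
\]
On the support of $1-\chi(\cdot/K)$ we have $|\xi\mp Ke_1|\gtrsim K+|\xi|$. So (\ref{w0}) yields
\[
\|Vw-h\|_{L^1_tH^j}\lesssim K^{j-\frac72}\qquad(j\leq2).
\]
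Hence the integral in (ii) is $O(K^{-1/2})$.

It remains to prove (iii). Since $V$ is symmetric,
\[
\frac d{dt}P(w)=-\la\nabla w,h\ra=\tfrac12\la(\nabla V)w,w\ra+\la\nabla w,Vw-h\ra .
\]
We integrate over $\R$. The last term contributes $O(K^{-1})$. In the first term, the parts containing $w_1$ contribute $O(K^{-3})$. The part $\Re\int\nabla V_2\,\bar a_t^2e^{-2iKx_1}dx$ contributes $O(K^{-1})$, after one integration by parts in $x_1$. We are left with $\frac12\iint\nabla V_1|a_t|^2\,dx\,dt$.

Put $t=s/K^3$. On the support of $\hat a$ we have $t|\xi+Ke_1|^4=sK+4s\xi_1+O(s/K)$. So, for fixed $s$, $K^{-3}|a_t|^2\to|a(x+4se_1)|^2$ in $L^1$. By (\ref{w0}) and dominated convergence, the remaining term tends to
\[
\frac12\iint\nabla V_1(0,x)|a(x+4se_1)|^2\,dx\,ds=\frac18\int\nabla\bar V(x')|a(x)|^2\,dx=e_2 .
\]
Here we used (\ref{norma}) and the symmetry in $(x_3,\dots,x_n)$. Taking $K$ large completes the proof. \qed

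\section{Nondegeneracy of the ground state}\label{sec:ND}

In this section we prove Proposition \ref{prop:ND}. See \cite{ST} for an analogous result on bounded domains.

Let $Q_*=c_n'(1+|x|^2)^{-\frac{n-4}2}$ solve $\Delta^2Q_*=Q_*^{p_*}$. Let $V_*:=Q_*^{p_*-1}$ and $\Lambda:=\frac{n-4}2+x\cdot\nabla$. We use two known results.
\begin{itemize}
\item Normalized real optimizing sequences of the Sobolev inequality $S_*\|f\|_{p_*+1}^2\leq\|\Delta f\|_2^2$ converge in $\dot H^2$ to a multiple of $Q_*$, up to subsequences, dilations and translations \cite{Lieb,Lions}. No translations are needed for radial sequences.
\item The eigenvalues of $\Delta^{-2}V_*$ on $\dot H^2$ are $1$, with eigenspace $\R Q_*$; $1/p_*$, with eigenspace $\spn\{\Lambda Q_*,\partial_jQ_*\}$; and a sequence of smaller ones \cite{LW}.
\end{itemize}

Let $Q_p$ minimize $(\|\Delta f\|_2^2+\|f\|_2^2)/\|f\|_{p+1}^2$ among real radial functions, with minimum $S_p$. It exists since the radial embedding is compact. Normalize it to solve $\Delta^2Q_p+Q_p=F(Q_p)$. It suffices to show that, along a subsequence of any sequence $p\uparrow p_*$, $Q_p$ is eventually a nondegenerate ground state.

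\underline{Step 1: convergence}. Concentrated test functions give $\limsup S_p\leq S_*$. H\"older's inequality gives $\|f\|_{p+1}\leq\|f\|_2^{\vartheta}\|f\|_{p_*+1}^{1-\vartheta}$ with $\vartheta\to0$. It follows that $S_p\to S_*$, that $\|Q_p\|_2\to0$, and that $Q_p$ is an optimizing sequence with $\|\Delta Q_p\|_2^2\to S_*^{n/4}=\|\Delta Q_*\|_2^2$. So, for suitable $\lambda=\lambda_p$,
\[
\tilde Q:=\pm\lambda^{\frac{n-4}2}Q_p(\lambda\,\cdot)\to Q_*\quad\text{in }\dot H^2\text{ and a.e.}
\]
Since $\|\tilde Q\|_2=\lambda^{-2}\|Q_p\|_2$, we have $\lambda\to0$. The equation becomes
\[
(\Delta^2+\lambda^4)\tilde Q=V_p\tilde Q,\qquad V_p:=\lambda^{\frac{(n-4)(p_*-p)}2}|\tilde Q|^{p-1}.
\]
Passing to the limit in distributions, we see that $\lambda^{p_*-p}\to1$. Now
\[
\|\tilde Q\|_{n(p-1)/4}\leq\|\tilde Q\|_2^{\vartheta'}\|\tilde Q\|_{p_*+1}^{1-\vartheta'},\qquad\vartheta'=O(p_*-p),\qquad\|\tilde Q\|_2\leq\lambda^{-2}.
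\]
Hence $\limsup\|V_p\|_{n/4}\leq\|V_*\|_{n/4}$, and so $V_p\to V_*$ in $L^{n/4}$.

\underline{Step 2: the spectrum}. Fix $\frac n{n-4}<r_0<p_*$ and let $\mathcal B:=L^{r_0}\cap L^{p_*+1}$. This space contains $H^2$, $Q_*$, $\Lambda Q_*$ and $\partial_jQ_*$. The kernel of $(\Delta^2+\lambda^4)^{-1}$ is $O(|x|^{4-n})$ uniformly in $\lambda$, and it tends pointwise to that of $\Delta^{-2}$. By the Hardy--Littlewood--Sobolev inequality,
\[
\|(\Delta^2+\lambda^4)^{-1}V\|_{\mathcal B\to\mathcal B}\lesssim\|V\|_{n/4}.
\]
We approximate $V_*$ by functions in $C_c^\infty$ and apply dominated convergence to the kernels. This shows that the compact operators $G_p:=(\Delta^2+\lambda^4)^{-1}V_p$ tend to $\Delta^{-2}V_*$ in norm on $\mathcal B$. Their eigenfunctions with nonzero eigenvalues lie in $H^2$, where $G_p$ is self-adjoint for the inner product defined by $\Delta^2+\lambda^4$.

It follows that $G_p$ has exactly $n+2$ eigenvalues above a fixed number slightly smaller than $1/p_*$. One is $1$, with eigenfunction $\tilde Q$. Then $n$ of them equal $1/p$, with eigenfunctions $\partial_j\tilde Q$. The last one, $\nu_p$, has a radial eigenfunction $\psi$ that tends to $\Lambda Q_*$ in $\mathcal B$. Since $\tilde Q$ is a radial minimizer, $L_+:=\Delta^2+\lambda^4-pV_p$ has index one on radial functions. Thus $\nu_p\leq1/p$.

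\underline{Step 3: the radial mode}. Suppose that $\nu_p=1/p$ along a subsequence, so that $L_+\psi=0$. Since $L_+(x\cdot\nabla\tilde Q+\frac4{p-1}\tilde Q)=-4\lambda^4\tilde Q$, we get $\la\psi,\tilde Q\ra=0$. By Plancherel's theorem this reads
\begin{equation}\label{orth}
\int\frac{\widehat{V_p\tilde Q}(\xi)\,\widehat{V_p\psi}(\xi)}{(|\xi|^4+\lambda^4)^2}\,d\xi=0 .
\end{equation}
By Step 2, $\tilde Q\to Q_*$ in $\mathcal B$. Hence $V_p\tilde Q\to Q_*^{p_*}$ and $V_p\psi\to V_*\Lambda Q_*$ in $L^1$, and both are bounded in $L^{\frac{2n}{n+4}}\subset\dot H^{-2}$. By scaling,
\[
p_*\int V_*\Lambda Q_*=-\frac{n-4}2\int Q_*^{p_*}<0 .
\]
So the numerator in (\ref{orth}) is less than a negative constant on a fixed ball around $0$. Outside this ball the integral stays bounded. Inside, it tends to $-\infty$, because $n\leq7$ and $\lambda\to0$. This contradicts (\ref{orth}).

Therefore $\nu_p<1/p$. So $L_+$ has index one and kernel $\spn\{\partial_j\tilde Q\}$, while $L_-:=\Delta^2+\lambda^4-V_p$ is nonnegative with kernel $\R\tilde Q$. Up to the rescaling, these are the restrictions of $L_{Q_p}$ to real and to imaginary functions. \qed

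\begin{thebibliography}{99}

\bibitem{AAS} N. Akhmediev, A. Ankiewicz, J. M. Soto-Crespo, \emph{Multisoliton solutions of the complex Ginzburg--Landau equation}, Phys. Rev. Lett. 79 (1997).

\bibitem{BKS} M. Ben-Artzi, H. Koch, J.-C. Saut, \emph{Dispersion estimates for fourth order Schr\"odinger equations}, C. R. Acad. Sci. Paris 330 (2000).

\bibitem{BL} T. Boulenger, E. Lenzmann, \emph{Blowup for biharmonic NLS}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{BA} A. V. Buryak, N. Akhmediev, \emph{Stability criterion for stationary bound states of solitons with radiationless oscillating tails}, Phys. Rev. E 51 (1995).

\bibitem{CF} J.-B. Casteras, J. F\"oldes, \emph{Existence of traveling waves for a fourth order Schr\"odinger equation with mixed dispersion in the Helmholtz regime}, arXiv:2103.11440.

\bibitem{CHS} X. Chen, J. Holmer, S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.

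\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).

\bibitem{GSS} M. Grillakis, J. Shatah, W. Strauss, \emph{Stability theory of solitary waves in the presence of symmetry, II}, J. Funct. Anal. 94 (1990).

\bibitem{Guo} Q. Guo, \emph{Scattering for the focusing $L^2$-supercritical and $\dot H^2$-subcritical biharmonic NLS equations}, Comm. Partial Differential Equations 41 (2016).

\bibitem{Har} P. Hartman, \emph{Ordinary Differential Equations}, Wiley, 1964.

\bibitem{HJW} A. Hassell, Q. Jia, X. Wu, \emph{Scattering in spacetime cones for the nonlinear Schr\"odinger equation}, arXiv:2610.29265.

\bibitem{Jia} Q. Jia, \emph{Scattering for the focusing $H^{1/2}$-critical nonlinear Schr\"odinger equation with large data}, arXiv:2608.20072.

\bibitem{KS} V. I. Karpman, A. G. Shagalov, \emph{Stability of solitons described by nonlinear Schr\"odinger-type equations with higher-order dispersion}, Phys. D 144 (2000).

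\bibitem{Lieb} E. H. Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. 118 (1983).

\bibitem{LZ} Z. Lin, C. Zeng, \emph{Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs}, Mem. Amer. Math. Soc. 275 (2022).

\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, part 1}, Rev. Mat. Iberoam. 1 (1985).

\bibitem{LW} G. Lu, J. Wei, \emph{On a Sobolev inequality with remainder terms}, Proc. Amer. Math. Soc. 128 (2000), 75--84.

\bibitem{Mer} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).

\bibitem{Pau} B. Pausader, \emph{Global well-posedness for energy critical fourth-order Schr\"odinger equations in the radial case}, Dyn. Partial Differ. Equ. 4 (2007).

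\bibitem{Roy} T. Roy, \emph{A weak form of the soliton resolution conjecture for high-dimensional fourth-order Schr\"odinger equations}, J. Hyperbolic Differ. Equ. 14 (2017), 249--300.

\bibitem{ST} T. Sato, F. Takahashi, \emph{A nondegeneracy result for least energy solutions to a biharmonic problem with nearly critical exponent}, RIMS K\^oky\^uroku Bessatsu B15 (2009).

\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).

\end{thebibliography}

\end{document}
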